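\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}

\title[The closure of $H^\infty$ in the Bloch space]{The closure of $H^\infty$ in the Bloch space\\ and Volterra operators with bounded symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the closure of $H^\infty$ in the Bloch space of the unit disk, a problem posed by Anderson, Clunie and Pommerenke in 1974. The distance from a Bloch function to $H^\infty$ is comparable to the linear growth rate, in $k$, of the largest difference between its mean on an arc and its mean on a set obtained from that arc by $k$ successive halvings. This determines which Volterra operators on Bergman spaces, and from Hardy to Bergman spaces at the critical exponent, are norm limits of Volterra operators with bounded symbols. We also describe the closure of the Lipschitz functions in the Zygmund class of the circle. The proof uses barriers for dyadic martingales, averaging over dyadic grids, and a duality argument based on Green's formula.
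\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the unit disk and $\T$ the unit circle. To an analytic function $b$ on $\D$ one associates the Volterra operator
$$J_bf(z)=\int_0^z f(w)b'(w)\,dw,\qquad z\in\D.$$

The norm of $J_b$ between the Hardy spaces $H^p$ and the weighted Bergman spaces $A^p_\alpha$ is well understood. The theory began with Pommerenke \cite{Pom} and was developed by Aleman, Cima and Siskakis \cite{AC,AS}, and on the unit ball by Pau \cite{Pau}. Miihkinen, Pau, Per\"al\"a and Wang \cite{MPPW} settled the cases in which one space is a Hardy space and the other a Bergman space; see \cite{ZG} for a recent extension. In a large range of parameters the norm is comparable to $\sup_{z}(1-|z|^2)^\gamma|b'(z)|$ for a suitable $\gamma$. The value $\gamma=1$ gives the Bloch space $\B$, with the seminorm
$$\|b\|_{\B}=\sup_{z\in\D}\,(1-|z|^2)|b'(z)|.$$
It occurs for $J_b:A^q_\alpha\to A^q_\alpha$, and for $J_b:H^p\to A^q_\alpha$ when $q=(2+\alpha)p$.

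Which of these operators are norm limits of Volterra operators with bounded symbols? For $\gamma<1$ every symbol is bounded. For $\gamma>1$ the condition is that $(1-|z|^2)^\gamma|b'(z)|\to0$ as $|z|\to1$. For $\gamma=1$ the question asks for the closure of $H^\infty$ in $\B$. This problem was posed by Anderson, Clunie and Pommerenke \cite{ACP} in 1974. It is recorded as open in \cite{MN,GMP,LM,LN}, and we know of no earlier solution.

Two necessary conditions are known. Jones proved that $b$ lies in the Bloch closure of $BMOA$ if and only if, for every $\eps>0$, the restriction of $(1-|z|^2)^{-1}dA(z)$ to the set where $(1-|z|^2)|b'(z)|\ge\eps$ is a Carleson measure; see \cite{GZ}. The closure of $H^p\cap\B$ was described through the same sets by Monreal Gal\'an and Nicolau \cite{MN}, and by Galanopoulos, Monreal Gal\'an and Pau \cite{GMP}. No condition on the size of $b'$ can work for $H^\infty$: the functions $(1-z)^i$ and $\log(1-z)$ have derivatives of comparable modulus, the first is bounded, and the second is not in the closure.

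The second condition is related to the spectrum of $J_b$. Limani and Malman \cite{LM} showed that $J_b$ is quasinilpotent on Bergman spaces when $b$ is in the closure of $H^\infty$, and conjectured the converse. Limani and Nicolau \cite{LN} disproved this. They showed that quasinilpotence corresponds to the weaker condition
\begin{equation}\label{LNcond}
|b(z)-b(w)|\le\eps\,\beta(z,w)+C(\eps),\qquad z,w\in\D,\quad \eps>0,
\end{equation}
where $\beta$ is the hyperbolic metric. We will see that the two conditions together are still not sufficient.

Our characterization uses boundary means. We identify $\T$ with $\mathbb R/\mathbb Z$ through $\zeta=e^{2\pi ix}$. An \emph{arc} is an interval $I=[x,x+h)$ with $0<h\le1$, and $I_-$, $I_+$ are its left and right halves. A Bloch function need not have radial limits, but the mean
$$b_E=\lim_{r\to1}\frac1{|E|}\int_E b(re^{2\pi ix})\,dx$$
exists whenever $E$ is a finite union of arcs.

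A \emph{halving} of a finite family of disjoint arcs is the following operation: divide each arc into finitely many arcs in any way, and from each piece $K$ keep either $K_-$ or $K_+$. We denote by $\Hh_k(I)$ the class of all unions of families obtained from $\{I\}$ by $k$ successive halvings, with $\Hh_0(I)=\{I\}$. Each $E\in\Hh_k(I)$ has measure $2^{-k}|I|$. Put
\begin{equation}\label{Lambda}
\Lambda_k(b)=\sup_I\ \sup_{E\in\Hh_k(I)}|b_E-b_I|,\qquad
\Lambda(b)=\lim_{k\to\infty}\frac{\Lambda_k(b)}k.
\end{equation}
The limit exists because $\Lambda_k(b)$ is subadditive in $k$. We can now state the main result.

\begin{theorem}\label{main}
Let $b\in\B$. The following statements hold with absolute constants.
\begin{itemize}
\item[(1)] We have
$$\dist_{\B}(b,H^\infty)\asymp\Lambda(b).$$
In particular, $b$ belongs to the closure of $H^\infty$ in $\B$ if and only if $\Lambda_k(b)=o(k)$.
\item[(2)] For every $k\ge1$ there is $g\in H^\infty$ with
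$$\|b-g\|_{\B}\lesssim\frac{\Lambda_k(b)}{k},\qquad \|g\|_\infty\lesssim k\,\Lambda_k(b).$$
\item[(3)] The distance in {\rm(1)} is also comparable to the infimum of the numbers $\eps>0$ with this property: each of the four functions $\pm\re b$, $\pm\im b$ differs by a bounded function from a subharmonic function $s\in C^2(\D)$ satisfying $(1-|z|^2)|\nabla s(z)|\le\eps$.
\end{itemize}
\end{theorem}

\begin{coro}\label{volterra}
Let $0<q<\infty$ and $\alpha>-1$, and let $X$ be either $A^q_\alpha$ or $H^{q/(2+\alpha)}$. Then, with constants depending on $q$ and $\alpha$,
$$\inf_{g\in H^\infty}\|J_b-J_g\|_{X\to A^q_\alpha}\asymp\Lambda(b),\qquad b\in\B.$$
\end{coro}

The formula lies between two known results, which correspond to other choices of sets $E\subset I$ of measure $2^{-k}|I|$ in \eqref{Lambda}. If only arcs are allowed, the vanishing of the limit is a restatement of \eqref{LNcond}. If all measurable sets are allowed, the limit measures the exponent in the John--Nirenberg inequality. By the theorems of Garnett and Jones \cite{GJ1} and of Jones \cite{Jo}, it is then comparable to the distance from $b$ to $H^\infty$ in $BMOA$. Thus item (1) is the Bloch space counterpart of those theorems.

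The proof has two steps. In the first, the halving sets provide an upper and a lower barrier, and a dyadic martingale with small jumps can be kept between them. We then average over the translates of the dyadic grid, an idea of Garnett and Jones \cite{GJ2} which was adapted to the Zygmund class by Nicolau and Soler i Gibert \cite{NS}. This produces a bounded harmonic approximation. In the second step we make the approximation analytic without losing the smallness of the error. The argument there is modelled on the Fefferman--Stein proof of the $H^1$--$BMO$ duality \cite{FS}.

Section \ref{prelim} recalls the classical facts that we use, and Section \ref{lemmas} contains the lemmas on halving sets. The two steps are carried out in Sections \ref{harmonic} and \ref{analytic}. Section \ref{remarks} treats the Zygmund class and gives two examples. One of them shows that the bound for $\|g\|_\infty$ in item (2) is sharp up to a logarithm.

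We write $A\lesssim B$ if $A\le CB$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The constants are absolute unless we say otherwise. Area measure $dA$ is normalized so that $\D$ has area one, and $A^q_\alpha$ is the space of analytic functions in $L^q((1-|z|^2)^\alpha dA)$. An integrable function on $\T$ is identified with its Poisson integral.

\section{Preliminaries}\label{prelim}

\subsection{Harmonic Bloch functions and their means}

For a complex harmonic function $u$ on $\D$ we put
$$\|u\|_{\B}=\sup_{z\in\D}\,(1-|z|^2)\big(|\partial u(z)|+|\db u(z)|\big),$$
and we write $u\in\B_h$ if this is finite. Then $L^\infty(\T)\subset\B_h$, and every $u\in\B_h$ has the form $b_1+\overline{b_2}$ with $b_1,b_2\in\B$.

If $b\in\B$ and $b(0)=0$, then $b$ grows at most logarithmically, so a primitive $F$ of $b(z)/z$ is continuous on $\overline\D$. Moreover,
$$2\pi i\int_{x_1}^{x_2}b(re^{2\pi ix})\,dx=F(re^{2\pi ix_2})-F(re^{2\pi ix_1}).$$
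Hence for $u\in\B_h$ the limit defining $u_E$ exists, uniformly over the translates of $E$. We define $\Lambda_k(u)$ and $\Lambda(u)$ by \eqref{Lambda}. If $u_r(\zeta)=u(r\zeta)$ and $P_r$ is the Poisson kernel, then $(u_r)_E=\int_0^1P_r(t)\,u_{E+t}\,dt$. Since $\Hh_k(I+t)$ consists of the translates of the sets in $\Hh_k(I)$, we get
\begin{equation}\label{dil}
\Lambda_k(u_r)\le\Lambda_k(u),\qquad 0<r<1.
\end{equation}

\subsection{Equivalent seminorms}

A continuous periodic function $F$ belongs to the Zygmund class if
$$\|F\|_*=\sup_{x}\ \sup_{0<h\le1/2}\frac{|F(x+h)+F(x-h)-2F(x)|}{2h}<\infty.$$
The next theorem is due to Zygmund \cite{Zy}; see also \cite[Chapter 5]{Du}.

\begin{known}\label{zyg}
For $u\in\B_h$ one has $\|u\|_{\B}\asymp\sup_I|u_{I_+}-u_I|$. The functions $u\in\B_h$ with $u(0)=0$ are exactly the Poisson integrals of the distributional derivatives of the functions $F$ in the Zygmund class, and the supremum equals $\|F\|_*$.
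\end{known}

The description of $\B_h$ by dyadic blocks, for which we refer to \cite[Appendix 2]{Pe}, is needed only in Proposition \ref{sharp}.

\begin{known}\label{blocks}
There are trigonometric polynomials $W_j$, $j\ge0$, with $\|W_j\|_1\lesssim1$, with frequencies in $2^{j-1}<|n|<2^{j+1}$, and with $\sum_j\widehat W_j(n)=1$ for $n\ne0$, such that $\|u\|_{\B}\asymp\sup_j\|W_j*u\|_\infty$ for all $u\in\B_h$.
\end{known}

\subsection{Green's formula and integral estimates}

Let $d\lambda(z)=\log|z|^{-2}\,dA(z)$. For $\rho\in C^2(\overline\D)$, Green's formula reads
\begin{equation}\label{green}
\int_\T\rho\,dx-\rho(0)=\int_\D\partial\db\rho\,d\lambda .
\end{equation}
If $v$ is bounded and harmonic, then $|\nabla v|^2d\lambda$ is a Carleson measure. Together with Carleson's embedding theorem this gives the following estimate; see \cite[Chapters II and VI]{Ga}.

\begin{known}\label{carleson}
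If $v\in L^\infty(\T)$ and $f\in H^1$, then
$$\int_\D|f|\,|\db v|^2\,d\lambda\lesssim\|v\|_\infty^2\|f\|_{H^1}.$$
\end{known}

We also use a case of the Forelli--Rudin estimates \cite[Theorem 1.12]{Zhu}:
\begin{equation}\label{FR}
\int_\D\frac{dA(\xi)}{|1-z\overline\xi|^3}\lesssim\frac1{1-|z|^2},\qquad z\in\D.
\end{equation}

\section{Lemmas on halving sets}\label{lemmas}

The first lemma gives the easy half of the distance formula.

\begin{lemma}\label{basic}
Let $u\in\B_h$. Then $\Lambda_1(u)=\sup_I|u_{I_+}-u_I|$ and $\Lambda_{k+l}(u)\le\Lambda_k(u)+\Lambda_l(u)$. Consequently the limit $\Lambda(u)$ exists and equals $\inf_k\Lambda_k(u)/k$. Moreover, for every $v\in L^\infty(\T)$,
\begin{equation}\label{lower}
\Lambda_k(u)\le2\|v\|_\infty+k\,\Lambda_1(u-v).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $E\in\Hh_1(I)$ comes from a division of $I$ into arcs $K$. Then $u_E-u_I$ is a convex combination of numbers $u_{K_\pm}-u_K=\pm(u_{K_+}-u_K)$. Since also $I_+\in\Hh_1(I)$, the formula for $\Lambda_1$ follows, and $\Lambda_1(u)$ is finite by Theorem \ref{zyg}.

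Let $E\in\Hh_{k+l}(I)$. Let $\{J\}$ be the family present after the first $k$ halvings, and $G$ its union. Then $E\cap J\in\Hh_l(J)$ for each $J$, and
$$u_E-u_I=(u_G-u_I)+\sum_J\frac{|J|}{|G|}\,(u_{E\cap J}-u_J).$$
This proves subadditivity. Finally, $\Lambda_k(u)\le\Lambda_k(v)+\Lambda_k(u-v)$, which gives \eqref{lower}.
\end{proof}

Next we construct the barriers. Averaging over the number of halvings is what turns a bound for $k$ steps into a bound for one step that is $k$ times smaller.

\begin{lemma}\label{barrier}
Let $\varphi$ be real and continuous on $\T$, and suppose that $\Lambda_k(\varphi)\le k\eps$. There are real numbers $L(J)$ and $U(J)$, defined for all arcs $J$ and continuous under translation of $J$, such that
\begin{gather}
\varphi_J-k\eps\le L(J)\le\varphi_J\le U(J)\le\varphi_J+k\eps,\label{b1}\\
L(J_+)+L(J_-)\le2L(J),\qquad U(J_+)+U(J_-)\ge2U(J),\label{b2}\\
L(J_\pm)\le L(J)+\eps,\qquad U(J_\pm)\ge U(J)-\eps.\label{b3}
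\end{gather}
\end{lemma}

\begin{proof}
For $m\ge0$ put $S_m(J)=\sup\{\varphi_E:E\in\Hh_m(J)\}$, and define
$$L(J)=\frac1k\sum_{m=1}^kS_m(J)-k\eps.$$
These quantities are continuous under translation because $\varphi$ is uniformly continuous. In a halving we may always keep the half on which $\varphi$ has the larger mean, so $S_m(J)$ is nondecreasing in $m$. Thus $\varphi_J\le S_m(J)\le\varphi_J+k\eps$ for $0\le m\le k$, which gives \eqref{b1} for $L$.

If $E_+\in\Hh_m(J_+)$ and $E_-\in\Hh_m(J_-)$, then $E_+\cup E_-\in\Hh_m(J)$, and the two sets have the same measure. Hence $S_m(J_+)+S_m(J_-)\le2S_m(J)$, which gives \eqref{b2} for $L$.

Since $\Hh_m(J_\pm)\subset\Hh_{m+1}(J)$, we have $S_m(J_\pm)\le S_{m+1}(J)$. Therefore
$$\sum_{m=1}^kS_m(J_\pm)=\sum_{m=0}^{k-1}S_m(J_\pm)+S_k(J_\pm)-\varphi_{J_\pm}\le\sum_{m=1}^kS_m(J)+k\eps.$$
This is \eqref{b3} for $L$. To obtain $U$, apply the construction to $-\varphi$ and change the sign.
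\end{proof}

\begin{lemma}\label{step}
Let $L$ and $U$ be as in Lemma \ref{barrier}, and let $L(J)\le X\le U(J)$. Then the number
$$c=\max\{-\eps,\ L(J_+)-X,\ X-U(J_-)\}$$
satisfies $|c|\le\eps$ and $L(J_\pm)\le X\pm c\le U(J_\pm)$.
\end{lemma}

\begin{proof}
We have to show that $c$ lies in the three intervals
$$[-\eps,\eps],\qquad[L(J_+)-X,\ U(J_+)-X],\qquad[X-U(J_-),\ X-L(J_-)].$$
They are nonempty by \eqref{b1}. By \eqref{b3} we have $L(J_\pm)-X\le\eps$ and $U(J_\pm)-X\ge-\eps$, so the first interval meets the other two. By \eqref{b2},
$$L(J_+)+L(J_-)\le2X\le U(J_+)+U(J_-),$$
so the last two intervals meet. Hence no left endpoint exceeds a right endpoint. The largest left endpoint, which is $c$, therefore belongs to all three intervals.
\end{proof}

The last lemma is a form of the averaging principle of \cite{GJ2,NS}. We include a short proof. Let $h_J$ be the Haar function $1_{J_+}-1_{J_-}$, regarded as a function on $\T$, and put
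$$J(t,j,l)=\big[t+l2^{-j},\,t+(l+1)2^{-j}\big),\qquad 0\le l<2^j.$$

\begin{lemma}\label{average}
Let $c_{j,l}$ be measurable functions on $[0,1]$ with $|c_{j,l}|\le\eps$, and let
$$\psi=\int_0^1\sum_{j=0}^{N-1}\sum_{l=0}^{2^j-1}c_{j,l}(t)\,h_{J(t,j,l)}\,dt.$$
Then $\Lambda_1(\psi)\le3\eps$.
\end{lemma}

\begin{proof}
The function $h_J$ has total variation $4$ on $\T$, and it has a periodic primitive, supported on $J$, of $L^1$ norm $|J|^2/4$. Integrating by parts, in either direction, we get for any two arcs
$$\int_0^1\Big|\int_\T h_{J+t}\,h_I\,dx\Big|\,dt\le\min\{|I|,|J|\}^2.$$
Fix $I$, and choose $j_0\ge0$ so that $\tau=2^{j_0}|I|\in(1/2,1]$. Then
$$|\psi_{I_+}-\psi_I|=\frac1{|I|}\Big|\int_\T\psi\,h_I\,dx\Big|
\le\eps\sum_{j\le j_0}2^j|I|+\eps\sum_{j>j_0}\frac{2^{-j}}{|I|}
\le\eps\Big(2\tau+\frac1\tau\Big)\le3\eps.$$
The claim now follows from Lemma \ref{basic}.
\end{proof}

\section{The harmonic case}\label{harmonic}

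For real harmonic functions we can compute the whole $K$-functional between $L^\infty$ and $\B_h$, with explicit constants.

\begin{theorem}\label{real}
Let $u\in\B_h$ be real and $k\ge1$. There is a real function $v\in L^\infty(\T)$ with
$$\|v\|_\infty\le\Lambda_k(u),\qquad\Lambda_1(u-v)\le\frac{3\Lambda_k(u)}k.$$
Consequently,
$$\Lambda_k(u)\le\inf_{v\in L^\infty}\big(2\|v\|_\infty+k\Lambda_1(u-v)\big)\le5\Lambda_k(u)$$
and
$$\Lambda(u)\le\inf_{v\in L^\infty}\Lambda_1(u-v)\le3\Lambda(u).$$
\end{theorem}

\begin{proof}
Put $\eps=\Lambda_k(u)/k$. Fix $r<1$ and let $\varphi=u_r$. By \eqref{dil}, Lemma \ref{barrier} applies to $\varphi$. Choose $N$ so large that the oscillation of $\varphi$ on each arc of length $2^{-N}$ is at most $1-r$.

Fix $t\in[0,1]$. We define numbers $X(J)$ on the arcs $J=J(t,j,l)$ by induction on $j$. For $J=[t,t+1)$ put $X(J)=\varphi_J=u(0)$. When $X(J)\in[L(J),U(J)]$ has been defined, let $c_{j,l}(t)$ be the number given by Lemma \ref{step}, and put $X(J_\pm)=X(J)\pm c_{j,l}(t)$. Then $X(J)$ stays between the barriers at every step. The functions $c_{j,l}$ are continuous and bounded in modulus by $\eps$.

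Consider
$$\psi_t=u(0)+\sum_{j=0}^{N-1}\sum_{l=0}^{2^j-1}c_{j,l}(t)\,h_{J(t,j,l)},\qquad \psi=\int_0^1\psi_t\,dt.$$
On each arc $J=J(t,N,l)$ the function $\psi_t$ equals $X(J)$. By \eqref{b1} and the choice of $N$, we have $|\varphi-\psi_t|\le k\eps+1-r$ on $\T$. Hence $v^{(r)}=\varphi-\psi$ satisfies
$$\|v^{(r)}\|_\infty\le k\eps+1-r,\qquad\Lambda_1(u_r-v^{(r)})\le3\eps,$$
where the second inequality is Lemma \ref{average}.

Let $v$ be a weak-$*$ limit of $v^{(r)}$ along a sequence $r\to1$. Then $\|v\|_\infty\le k\eps$. The mean of $u_r-v^{(r)}$ on any arc converges to that of $u-v$, so $\Lambda_1(u-v)\le3\eps$. The two consequences follow from these bounds and \eqref{lower}.
\end{proof}

For item (3) of Theorem \ref{main} we need to know that a subharmonic approximation controls the means on halving sets from one side.

\begin{proposition}\label{subh}
Let $u\in\B_h$ be real, and let $s\in C^2(\D)$ be subharmonic, with $(1-|z|^2)|\nabla s(z)|\le\eps$ and $|u-s|\le M$. Then
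$$u_I-u_E\le Ck\eps+2M+C\|u\|_{\B}$$
for every arc $I$ and every $E\in\Hh_k(I)$, where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Through $z=e^{2\pi i(x+iy)}$ we regard $s$ and $u$ as functions on the upper half-plane. Then $y|\nabla s|\lesssim\eps$. For an arc $J$ put
$$s[J]=\frac1{|J|}\int_Js(x,|J|)\,dx.$$
Both $s[J]$ and $s[J_\pm]$ are averages of values of $s$ on $J\times[|J|/2,|J|]$, so
\begin{equation}\label{s1}
|s[J_\pm]-s[J]|\lesssim\eps.
\end{equation}

Let $J$ be divided into finitely many arcs $K$, and let $\Omega$ be the union of the rectangles $K\times(|K|,|J|)$. The horizontal part of $\partial\Omega$ has length at most $2|J|$. The vertical part has length at most $2|J|+2\sum|K|=4|J|$. Green's identity for the functions $s$ and $y$ gives
$$0\le\iint_\Omega y\,\Delta s\,dx\,dy=\int_{\partial\Omega}y\,\frac{\partial s}{\partial n}-|J|\,s[J]+\sum_K|K|\,s[K].$$
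It follows that
\begin{equation}\label{s2}
s[J]\le\sum_K\frac{|K|}{|J|}\,s[K]+C\eps.
\end{equation}
Now let $E$ be the union of a family $\{J\}$ obtained from $I$ by $k$ halvings. Applying \eqref{s2} and \eqref{s1} at each halving, we get
\begin{equation}\label{s3}
s[I]\le\sum_J\frac{|J|}{|E|}\,s[J]+Ck\eps.
\end{equation}

The estimate \eqref{s2} also holds for $u$ and $-u$, with $\|u\|_{\B}$ in place of $\eps$. Dividing $J$ into equal arcs whose length tends to zero, we obtain $|u[J]-u_J|\lesssim\|u\|_{\B}$. Thus $|s[J]-u_J|\le M+C\|u\|_{\B}$ for every arc $J$, and \eqref{s3} gives the result.
\end{proof}

\section{The analytic case}\label{analytic}

Theorem \ref{real} approximates an analytic function by a bounded harmonic function $v$ for which $(1-|z|^2)|\db v|$ is small. We cannot simply discard the antianalytic part of $v$, since that part may be unbounded. We will cancel it with a bounded function of small Bloch seminorm.

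For analytic $a$, the next inequality is the familiar step in the proof of the $H^1$--$BMO$ duality.

\begin{lemma}\label{HS}
Let $a$ be a trigonometric polynomial, extended harmonically to $\D$, and let $h\ge0$ belong to $L^2(\lambda)$. Then
$$\int_\D h\,\big||\partial a|-|\db a|\big|\,d\lambda\le2\|a\|_{L^1(\T)}^{1/2}\Big(\int_\D|a|\,h^2\,d\lambda\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
For $\eta>0$ let $\rho=(|a|^2+\eta^2)^{1/2}$. Then $2|\partial\rho|\le|\partial a|+|\db a|$. Since $a$ is harmonic,
$$2\rho\,\partial\db\rho+2|\partial\rho|^2=\partial\db(\rho^2)=|\partial a|^2+|\db a|^2.$$
Therefore $4\rho\,\partial\db\rho\ge(|\partial a|-|\db a|)^2$, and \eqref{green} gives
$$\int_\D\frac{(|\partial a|-|\db a|)^2}{\rho}\,d\lambda\le4\big(\|a\|_{L^1(\T)}+\eta\big).$$
Apply the Cauchy--Schwarz inequality and let $\eta\to0$.
\end{proof}

\begin{theorem}\label{correction}
Let $0<\eps\le M$, and let $v\in L^\infty(\T)$ satisfy $\|v\|_\infty\le M$ and $(1-|z|^2)|\db v(z)|\le\eps$ on $\D$. Then there is $g\in H^\infty$ with
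$$\|v-g\|_{\B}\lesssim\eps,\qquad\|g\|_\infty\lesssim\frac{M^2}\eps.$$
\end{theorem}

\begin{proof}
For a trigonometric polynomial $a$ put
$$\ell(a)=\int_\D\db v\,\partial a\,d\lambda,\qquad P=\|a\|_{L^1(\T)},\qquad Q=\int_\D|\db a|\,dA.$$
We first show that
\begin{equation}\label{dual}
|\ell(a)|\lesssim\frac{M^2}\eps\,P+\eps\,Q.
\end{equation}

Write $a=a_1+\overline{a_2}$, where $a_1$ and $a_2$ are analytic polynomials and $a_2(0)=0$. Since the integral means of $a_2'$ are nondecreasing,
$$\|a_2\|_{H^1}\le\int_0^1\!\int_0^1|a_2'(re^{2\pi ix})|\,dx\,dr\le Q,\qquad\text{and so}\qquad\|a_1\|_{H^1}\le P+Q.$$
Theorem \ref{carleson} now gives $\int_\D|a|\,|\db v|^2d\lambda\lesssim M^2(P+Q)$.

We also have $\int_\D|\db v|\,|\db a|\,d\lambda\lesssim\eps Q$. On $|z|\ge1/2$ this follows from $\log|z|^{-2}\lesssim1-|z|^2$. On $|z|<1/2$ it follows from $|\db v|\le2\eps$ and $|\db a|\le4Q$.

Combining these two estimates with Lemma \ref{HS} for $h=|\db v|$, we obtain
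$$|\ell(a)|\le\int_\D|\db v|\,|\db a|\,d\lambda+\int_\D|\db v|\,\big||\partial a|-|\db a|\big|\,d\lambda\lesssim\eps Q+MP+M\sqrt{PQ}.$$
Since $M\le M^2/\eps$ and $2M\sqrt{PQ}\le M^2P/\eps+\eps Q$, this proves \eqref{dual}.

We regard $\ell$ as a linear functional on the subspace of $L^1(\T)\oplus L^1(\D)$ formed by the pairs $(a,\db a)$. By \eqref{dual} and the Hahn--Banach theorem, there are $w\in L^\infty(\T)$ and $\omega\in L^\infty(\D)$, with $\|w\|_\infty\lesssim M^2/\eps$ and $\|\omega\|_\infty\lesssim\eps$, such that
\begin{equation}\label{rep}
\ell(a)=\int_\T w\,a\,dx+\int_\D\omega\,\db a\,dA
\end{equation}
for all trigonometric polynomials $a$.

Take $a=z^n$ with $n\ge1$. Since $n^2\int_\D|z|^{2n-2}d\lambda=1$, we have $\ell(z^n)=\widehat v(-n)$. So \eqref{rep} says that $\widehat w(-n)=\widehat v(-n)$. Thus $g=v-w$ belongs to $H^\infty$, it satisfies $\|g\|_\infty\lesssim M^2/\eps$, and $\db w=\db v$.

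Next take $a=\overline z^{\,n}$ with $n\ge1$. Then $\ell(a)=0$, so $\widehat w(n)=-n\int_\D\omega(\xi)\,\overline\xi^{\,n-1}dA(\xi)$. Therefore
$$\partial w(z)=\sum_{n\ge1}n\,\widehat w(n)z^{n-1}=-\int_\D\omega(\xi)\,\frac{1+z\overline\xi}{(1-z\overline\xi)^3}\,dA(\xi).$$
By \eqref{FR} we get $(1-|z|^2)|\partial w(z)|\lesssim\eps$. Hence $\|v-g\|_{\B}=\|w\|_{\B}\lesssim\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We begin with (2). Apply Theorem \ref{real} to $\re b$ and to $\im b$, and then use Theorem \ref{zyg}. This gives a complex function $v\in L^\infty(\T)$ with
$$\|v\|_\infty\le C\Lambda_k(b),\qquad\|b-v\|_{\B}\le\frac{C\Lambda_k(b)}k,$$
where $C$ is absolute. If $\Lambda_k(b)=0$, we take $g=0$. Otherwise, since $\db v=\db(v-b)$, we can apply Theorem \ref{correction} with $M=C\Lambda_k(b)$ and $\eps=M/k$. The resulting function $g$ satisfies $\|b-g\|_{\B}\lesssim\eps$ and $\|g\|_\infty\lesssim kM$, which proves (2).

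Letting $k\to\infty$ in (2) gives $\dist_{\B}(b,H^\infty)\lesssim\Lambda(b)$. Conversely, \eqref{lower} and Theorem \ref{zyg} show that $\Lambda(b)\le\Lambda_1(b-g)\lesssim\|b-g\|_{\B}$ for every $g\in H^\infty$. This proves (1).

If $g\in H^\infty$, the harmonic functions $\pm\re(b-g)$ and $\pm\im(b-g)$ show that the infimum in (3) is at most $\|b-g\|_{\B}$. Conversely, let $\eps$ have the property in (3). Applying Proposition \ref{subh} to the four functions, we get $\Lambda_k(b)\le Ck\eps+C'$, where $C$ is absolute and $C'$ does not depend on $k$. Hence $\Lambda(b)\lesssim\eps$, and (3) follows from (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{volterra}]
Since $J_b-J_g=J_{b-g}$, it is enough to know that $\|J_b\|_{X\to A^q_\alpha}\asymp\|b\|_{\B}$; see \cite{AS} and \cite[Section 6.3]{MPPW}. We recall the reason, with constants depending on $q$ and $\alpha$. The description of Bergman spaces by derivatives gives
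$$\|J_bf\|_{A^q_\alpha}^q\asymp\int_\D|f|^q|b'|^q(1-|z|^2)^{q+\alpha}\,dA.$$
The upper estimate follows because $X\subset A^q_\alpha$. By subharmonicity, the integral is at least a constant times $|f(\xi)b'(\xi)|^q(1-|\xi|^2)^{q+2+\alpha}$ for every $\xi\in\D$. Evaluation at $\xi$ has norm comparable to $(1-|\xi|^2)^{-(2+\alpha)/q}$ on $X$, and the lower estimate follows.
\end{proof}

\section{Concluding remarks}\label{remarks}

\subsection{Lipschitz functions in the Zygmund class}

Nicolau and Soler i Gibert \cite{NS} estimated the distance in the Zygmund class to the functions with derivative in $BMO$. The corresponding question for Lipschitz functions is the real-variable form of the problem in \cite{ACP}. If $E$ is the union of disjoint arcs $[x_j,y_j)$, the mean of $F'$ on $E$ is $|E|^{-1}\sum_j(F(y_j)-F(x_j))$. Thus $\Lambda(F')$ is defined directly from the increments of $F$. Theorems \ref{zyg} and \ref{real} give the following answer.

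\begin{coro}
Let $F$ be a real function in the Zygmund class of $\T$. Then
$$\Lambda(F')\le\inf\{\|F-G\|_*:\ G\text{ is Lipschitz on }\T\}\le3\Lambda(F').$$
\end{coro}

\subsection{Comparison with the known necessary conditions}

The next example satisfies both Jones's condition and \eqref{LNcond}, but it is not in the closure of $H^\infty$.

\begin{proposition}
There is $b\in BMOA$ with $|b(z)-b(w)|\lesssim1+\sqrt{\beta(z,w)}$ and $\Lambda(b)>0$.
\end{proposition}

\begin{proof}
Let $\Gamma=\{\zeta\in\T:|\arg\zeta|\le\pi/4\}$. For $l\ge1$ choose a trigonometric polynomial $\psi_l$ with $0\le\psi_l\le1$, with mean at most $1/2$, and with $\psi_l\ge1-2^{-l-1}$ on $\Gamma$. For positive integers $N_l$ put
$$b_l(\zeta)=\zeta^{N_l}\prod_{j<l}\psi_j(\zeta^{N_j}),\qquad E_k=\{\zeta:\zeta^{N_l}\in\Gamma\text{ for }1\le l\le k\}.$$
We choose the $N_l$ inductively, with $N_0=1$. We require that $N_l$ be a multiple of $8^lN_{l-1}$, that $N_l\ge2\sum_{1\le j<l}N_j\deg\psi_j$, and that $|(b_l)_{E_k}|\le2^{-l}$ for $1\le k<l$. The last condition can be met by the Riemann--Lebesgue lemma.

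Then $b_l$ is an analytic polynomial with frequencies in $[N_l/2,2N_l]$, and $|b_l|\le1$. The mean of $\prod_{m\le j<l}\psi_j(\zeta^{N_j})$ is the product of the means of its factors, and so it is at most $2^{m-l}$. In particular, $b=\sum_lb_l$ converges in $H^1$, and $b(0)=0$.

Given an arc $I$, let $m\ge1$ be the least index with $N_m|I|\ge1$. By Bernstein's inequality, the oscillation of $\sum_{l<m}b_l$ on $I$ is $O(1)$. For $l\ge m$, the function $|b_l|$ is at most the product just considered, which has period $1/N_m\le|I|$. So the mean of $|b_l|$ on $I$ is at most $2^{m-l+1}$. Hence $b\in BMOA$.

Let $T=\beta(z,w)$ and $\delta=1-|z|$. Then $|z-w|\lesssim e^{2T}\delta$ and $1-|w|\gtrsim e^{-2T}\delta$, and
$$|b_l(z)-b_l(w)|\le\min\big\{2N_l|z-w|,\ |z|^{N_l/2}+|w|^{N_l/2}\big\}.$$
The terms with $N_l\delta\notin[e^{-2T},e^{2T}]$ therefore add up to $O(1)$. There are $O(1+\sqrt T)$ other terms, because $N_l/N_{l-1}\ge8^l$. This gives the estimate for $b(z)-b(w)$.

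Up to endpoints, $E_k$ belongs to $\Hh_{2k}([0,1))$. Indeed, to pass from $E_{k-1}$ to $E_k$, divide into arcs of length $1/(2N_k)$ and keep, twice in succession, the half adjacent to a multiple of $1/N_k$. On $E_k$ we have $\re b_l\ge1/(2\sqrt2)$ for all $l\le k$. Hence $\re b_{E_k}\ge k/3-1$, and $\Lambda(b)\ge1/6$.
\end{proof}

\subsection{The size of the analytic approximation}

The harmonic approximation in Theorem \ref{real} is bounded by $\Lambda_k$, whereas the analytic one in Theorem \ref{main} is bounded by a multiple of $k\Lambda_k$. This loss cannot be avoided, apart from a logarithm.

\begin{proposition}\label{sharp}
For every integer $N\ge4$ and every $\eta>0$ there are an analytic polynomial $b$ and a function $v\in L^\infty(\T)$, with $\|v\|_\infty\le8$ and $\|b-v\|_{\B}\le\eta$, such that
$$\|g\|_\infty+N\log N\,\|b-g\|_{\B}\gtrsim\sqrt N\qquad\text{for all }g\in H^\infty.$$
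\end{proposition}

\begin{proof}
We use the bounded Riesz products of Salem and Zygmund. For a large integer $m$ let
$$R_l=\prod_{j=1}^{l}\big(1+im^{-1/2}\re\zeta^{4^j}\big),\qquad 0\le l\le m,\qquad \sigma=\im R_m.$$
Then $|R_l|\le2$. The difference $R_l-R_{l-1}$ is bounded by $2m^{-1/2}$ and has frequencies in $\frac234^l\le|n|\le\frac434^l$. Moreover, $\sigma$ has mean zero and $\widehat\sigma(4^l)=1/(2\sqrt m)$ for $1\le l\le m$. If $p$ is the part of $\sigma$ with positive frequencies, then $\|p\|_2\le2$ and $\int\sigma p\,dx=\|p\|_2^2\ge1/4$.

Let $\psi$ be a trigonometric polynomial with $0\le\psi\le1$ which differs from $1-|1-\zeta|/2$ by at most $1/N$. Let $\kappa\ge0$ be the Fej\'er kernel with $\widehat\kappa(n)=\max\{1-|n|/N^2,0\}$. Since $\int|1-\zeta|^2\kappa\,dx=2/N^2$, we have $\int\psi\kappa\,dx\ge1-2/N$.

Take rapidly increasing integers $\mu_1<\nu_1<\dots<\mu_N<\nu_N$. Write $\sigma_j=\sigma(\zeta^{\mu_j})$, $p_j=p(\zeta^{\mu_j})$, $\psi_j=\psi(\zeta^{\nu_j})$ and $\kappa_j=\kappa(\zeta^{\nu_j})$, and put
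$$\chi_j=\psi_1\cdots\psi_j,\qquad K_j=\kappa_1\cdots\kappa_j,\qquad\Theta_j=N^{-1/2}(p_1+\dots+p_j),$$
with $\chi_0=K_0=1$ and $\Theta_0=0$. If the integers increase fast enough, the finitely many integrals of trigonometric polynomials below can be computed as if $\zeta^{\mu_1},\zeta^{\nu_1},\dots,\zeta^{\nu_N}$ were independent variables on $\T$. All the assertions below about frequencies then hold as well. Define
$$b=\sum_{j=1}^N\chi_{j-1}\sigma_j\,\zeta^{\nu_j},\qquad v=\sum_{j=1}^N\chi_{j-1}\sigma_j\,(\zeta^{\nu_j}-1),\qquad a=\Theta_NK_N.$$

The polynomial $b$ has only positive frequencies, and
$$|v|\le4\sum_{j=1}^N\chi_{j-1}\Big(1-\psi_j+\frac1N\Big)\le8.$$
The difference $b-v$ is the sum of the blocks $\chi_{j-1}\im(R_l-R_{l-1})(\zeta^{\mu_j})$. Each block is bounded by $2m^{-1/2}$ and has frequencies in $\frac124^l\mu_j\le|n|\le2\cdot4^l\mu_j$. By Theorem \ref{blocks}, $\|b-v\|_{\B}\lesssim m^{-1/2}$, and this is at most $\eta$ for large $m$.

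By independence,
$$\int_\T ba\,dx=N^{-1/2}\sum_{j=1}^N\Big(\int_\T\psi\kappa\,dx\Big)^{j-1}\int_\T\sigma p\,dx\int_\T\zeta\kappa\,dx\gtrsim\sqrt N.$$
The Cauchy--Schwarz inequality gives $\int|\Theta_j|K_l\,dx\le2$ for all $j$ and $l$. In particular, $\|a\|_1\le2$. We also have
$$a=\sum_{j=1}^NN^{-1/2}p_jK_{j-1}+\sum_{j=1}^N\Theta_jK_{j-1}(\kappa_j-1).$$
The first sum has only positive frequencies, so its product with any $f\in H^\infty$ has mean zero. The $j$th term of the second sum has $L^1$ norm at most $4$ and frequencies in $\nu_j/2\le|n|\le2N^2\nu_j$. This range meets $O(\log N)$ dyadic blocks. Hence Theorem \ref{blocks} gives $|\int fa\,dx|\lesssim N\log N\,\|f\|_{\B}$ for $f\in H^\infty$. Writing $b=g+(b-g)$ in $\int ba\,dx$ completes the proof.
\end{proof}

To see the consequence, fix a constant $C$ and let $k$ be large. Take $\eta=1/k$, and let $N$ be the largest integer with $\sqrt N\log N\le ck$, where $c>0$ is small in terms of $C$. By \eqref{lower} we have $\Lambda_k(b)\lesssim1$. So every $g\in H^\infty$ with $\|b-g\|_{\B}\le C\Lambda_k(b)/k$ satisfies
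$$\|g\|_\infty\gtrsim\frac{k}{\log k}\,\Lambda_k(b),$$
with a constant depending only on $C$.

\subsection{Volterra operators on the unit ball}

Let $\mathbb B_n$ be the unit ball of $\mathbb C^n$, $n\ge2$, and define the Volterra operators with the radial derivative, as in \cite{MPPW}. By Pau's theorem \cite{Pau}, the norm of $J_B$ on $H^p(\mathbb B_n)$ is comparable to the $BMOA$ seminorm of $B$. For $B(z)=b(z_1)$ this seminorm is comparable to $\|b\|_{\B}$. For any symbol it dominates the Bloch seminorm of the restriction to the first coordinate disk; see \cite{CRW,Zhu}. Extending and restricting the bounded approximations, we deduce from Theorem \ref{main} that
$$\inf_{G\in H^\infty(\mathbb B_n)}\|J_B-J_G\|_{H^p(\mathbb B_n)\to H^p(\mathbb B_n)}\asymp\Lambda(b),\qquad B(z)=b(z_1),$$
with constants depending on $n$ and $p$. Thus in several variables the halving sets already appear for operators on Hardy spaces. We do not obtain a characterization for general symbols on the ball, since the proof of Theorem \ref{correction} is one-dimensional.

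\end{document}
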